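\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\Cd}{\mathcal C_d}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\ii}{\mathrm i}
\newcommand{\dil}{\operatorname{dil}}

\begin{document}

\title[Tuning up to the roots]{Products of Mandelbrot sets in the
connectedness locus: tuning up to the roots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Every hyperbolic component of the Mandelbrot set $\M$ is the main body of a
small copy of $\M$ \cite{DH}. In degree $d\ge3$ the closest analogues are the
components of \emph{disjoint type}, where the $d-1$ critical points are
attracted to $d-1$ different cycles. One expects each of them to lie in a copy
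of $\M^{d-1}$.

Epstein and Yampolsky \cite{EY} constructed such products for the cubic
components whose periodic basins all meet at a fixed point. They embedded
$(\M\setminus\{1/4\})^2$ by intertwining surgery, and conjectured that the
embedding extends to all of $\M^2$ except the corner $(1/4,1/4)$.
Ha\"{\i}ssinsky \cite{Ha} studied the surgery independently; his paper should
also be consulted for intertwinings at the root, for whose existence we claim
no priority. Inou and Kiwi \cite{IK} obtained copies of $\M^{d-1}$ in every
degree for \emph{primitive} components, whose Fatou components have disjoint
closures. Shen and Wang \cite{SW} then settled primitive tuning for all types
of components.

In this paper we treat every component of disjoint type in every degree,
primitive or not. We construct the embedding and find exactly the points of
$\M^{d-1}$ to which it extends. In particular, the conjecture of Epstein and
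Yampolsky is false. For $c\ne1/4$, their embedding fails to extend to $(1/4,c)$
precisely when the critical orbit of $z^2+c$ lands on the $\beta$-fixed point.
These exceptions form a countable dense subset of $\partial\M$, and the
conjecture holds once they are removed.

We use no intertwining surgery, and we do not assume that $\M$ is locally
connected. Several ideas come from earlier work. Queer components are handled
as in \cite{IK}. Our puzzle argument is close to those of \cite{SW,Wa} and rests
on the rigidity theorem of \cite{KS,CDKS}. Lemma~\ref{rays} belongs to the
theory of Petersen and Zakeri \cite{PZ}. The index argument in \S\ref{corner}
develops Epstein's idea described in \cite[Appendix~A]{EY}. The other
discontinuity comes from parabolic implosion, which Inou \cite{In} used to prove
discontinuity of straightening maps of non-disjoint type; Zhang \cite{Zh} has
described a closely related enrichment of cubic parameter slices. For the edge
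$\{1/4\}\times\M$ taken by itself, compare the work on the parabolic Mandelbrot
set in \cite{Lo,PR2}.

\section{Preliminaries}\label{prelim}

We collect here the results to be quoted. A reader familiar with polynomial
dynamics needs only the terminology and \S\ref{straight}.

\subsection{Polynomial dynamics}
{\bf Rays, separation, parabolic cycles, puzzles}

Let $\Cd$ be the compact set of monic centered polynomials of degree $d$ with
connected Julia set; see \cite{M1} for background. For $P\in\Cd$ and rational
$\theta$, the external ray $R_P(\theta)$ lands at a point $z_P(\theta)$. Two
rational rays with a common landing point form a \emph{pair}. The pairs define
the \emph{rational lamination} $\lambda_P$, a closed equivalence relation on
$\mathbb Q/\mathbb Z$ \cite{K2}. Its restriction to periodic angles is the
\emph{periodic lamination}.

An angle is \emph{stable} for $P$ if its landing point is eventually mapped to
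a repelling cycle. The closed ray then depends continuously on the polynomial
in $\Cd$ at $P$. Finitely many stable rays whose landing points are not
precritical keep their landing pattern near $P$ \cite{GM}. Only finitely many
periodic angles are unstable.

\begin{thm}[\cite{GM,K1}]\label{sep}
Let $N$ be a common multiple of the periods of the non-repelling cycles and
periodic Fatou components of $P\in\Cd$. The rays fixed by $P^N$ cut the plane
into regions. Each region contains exactly one immediate parabolic basin or
fixed point of $P^N$ at which none of these rays lands.

Every attracting or irrationally indifferent cycle has an \emph{attached}
critical point, whose orbit meets no pair and is separated by no pair from the
orbit of a point of the cycle. Distinct cycles have distinct attached critical
points, and these do not lie in immediate parabolic basins.
\end{thm}

\begin{lem}\label{finite}
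Only finitely many monic centered polynomials of degree $d$ have $d-1$ distinct
cycles with given periods and given multipliers of modulus at most $1$.
\end{lem}

\begin{proof}
They form a constructible set. By the Fatou--Shishikura count none of their
critical points escapes, so this set is bounded.
\end{proof}

\begin{lem}\label{determine}
Two hyperbolic polynomials of disjoint type with the same periodic lamination
lie in the same hyperbolic component.
\end{lem}

\begin{proof}
It suffices to consider centers. Let $f$ be a center, $V$ a periodic Fatou
component, and $w\in J(f)\setminus\partial V$ a periodic point. Some image of the
regulated arc from the center of $V$ to $w$ has a critical point in its
interior. Otherwise an iterate would map the arc homeomorphically to itself,
contrary to the expansion of Hubbard trees \cite{Po}. That critical point is
periodic, so a periodic pair separates it from the corresponding image of $V$.
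Thus a periodic point lies on $\partial V$ exactly when no periodic pair
separates one of its images from the corresponding image of $V$.

The periodic components can also be read from the lamination: they occupy the
regions of Theorem~\ref{sep} whose fixed point is not the landing point of any
ray. Hence the periodic lamination determines the closure of the set of
periodic angles landing on each $\partial V$. These closures give the supporting
angles, which determine $f$ \cite{Po}.
\end{proof}

Let $O$ be a parabolic cycle. Its rays and its immediate basins have the same
period $r$. Let $\nu(O)$ be the number of cycles of these basins, and
$\kappa(O)\ge\nu(O)$ the number of critical points in them, with multiplicity. If
$P_k\to P$, then exactly $\nu(O)+1$ cycles of $P_k$ of bounded period, counted
with multiplicity, converge to $O$. Their periods divide $r$, and we say that
they \emph{collide} at $O$. We call $P$ \emph{tame} if $\kappa(O)=1$ for each of
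its parabolic cycles.

Let $Z$ be a finite union of repelling cycles, disjoint from the critical
orbits, with at least two rays at each point. Let $\Gamma_0$ consist of these
closed rays and an equipotential, and put $\Gamma_m=P^{-m}(\Gamma_0)$. The
\emph{pieces of depth $m$} are the components of $\C\setminus\Gamma_m$ that meet
$K(P)$, and the \emph{vertices} are the preimages of $Z$. A \emph{nest} is a
decreasing sequence of pieces, one of each depth. Its \emph{fiber} is the
intersection of their closures.

\subsection{Quadratic polynomials}
{\bf Wakes and the theorems of Yoccoz}

Write $f_c(z)=z^2+c$. We say that $c\in\M$ has \emph{type N} if $f_c$ has a
non-repelling cycle, \emph{type R} if $f_c$ is infinitely renormalizable, and
\emph{type Y} otherwise. A non-hyperbolic component of the interior of $\M$ is
\emph{queer}. The following facts are found in \cite{Hu,M2,Sc}.

\begin{itemize}
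\item[(Q1)] A parabolic parameter $c$ is the root of a hyperbolic component $H$.
In $H$, the rays of the parabolic cycle land on the repelling \emph{root
cycle}. If $c\ne1/4$, two of them form the \emph{characteristic pair}. The
\emph{wake} of $c$ is the closed subset of $\M$ where these two rays land
together; it is a neighborhood in $\M$ of each of its points except $c$. If $H$
is primitive, the characteristic pair is a limit of characteristic pairs of
strictly larger wakes.
\item[(Q2)] Let two distinct parameters lie in the same wakes. Then either they
have type R and lie in the same small copies of $\M$, or they lie in the closure
of one hyperbolic component and neither is a parabolic point other than its
root.
\item[(Q3)] A parameter of type N has arbitrarily small connected closed
neighborhoods in $\M$ whose relative boundary contains no point of type R. The
closure of a queer component consists of points of type R.
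\end{itemize}

\begin{lem}\label{quad}
Let $c$ have type Y or R, and let $E$ be a finite set of periodic or preperiodic
points of $f_c$. There are infinitely many cycles $Z$ whose puzzle has the
following property.

In type Y, every fiber is a point.

In type R, the critical fiber is the filled Julia set of a renormalization,
whose period is as large as we please. The closure of the critical orbit misses
$Z$. The critical fiber and the fibers containing points of $Z$ miss $E$.
\end{lem}

\begin{proof}
In type Y, take $Z$ to cut the last small Julia set. There are infinitely many
choices, because a parameter without non-repelling cycles lies in infinitely
many wakes. A periodic critical nest would give a further renormalization, so
Yoccoz's theorem applies \cite{Hu,M3,KS}. In type R, take the dividing fixed
point of a renormalization so deep that its small Julia sets miss $E$. The
critical fiber is then the next small Julia set.
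\end{proof}

\subsection{Straightening}\label{straight}
{\bf Small Julia sets, contact angles, tuned laminations}

From now on $f_0\in\Cd$ is the center of a component of disjoint type, $d\ge3$,
$n=d-1$, and $\lambda_0=\lambda_{f_0}$. Let $U_1,\dots,U_n$ be the critical Fatou
components, with periods $p_1,\dots,p_n$. Let $A_j$ be the set of angles of rays
landing on $\partial U_j$, and let $\pi_j:A_j\to\mathbb R/\mathbb Z$ give the
internal angle of the landing point.

The Hubbard tree of $f_0$ meets $\partial U_j$ in a finite set, whose internal
angles form a set $E_j$. The periodic angles in $E_j$ are the \emph{contact
angles}; they mark the periodic points of $\partial U_j$ where several rays
land. Let $T_j\subset\M$ be the finite set of parameters for which a ray with one
of these angles lands on a parabolic cycle.

Let $\cR$ be the set of $P\in\Cd$ such that $\lambda_P\supset\lambda_0$ and the rays
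in $A_j$ over contact angles land at repelling points. By the usual thickening,
$P\in\cR$ has quadratic-like restrictions of $P^{p_j}$ with connected filled
Julia sets $K_j=K_j(P)$, containing critical points $\omega_j$. Straightening
them gives a continuous map \cite{DH,IK}
\[
\chi:\cR\to\M^n,\qquad \chi(P)=x=(c_1,\dots,c_n).
\]
A ray with rational angle $\theta\in A_j$ lands at the point of $K_j$ that
corresponds to the landing point of the ray $\pi_j(\theta)$ of $f_{c_j}$. Distinct
cycles of $f_{c_j}$ correspond to distinct cycles of $P$.

The forward images of the $K_j$ are the \emph{small Julia sets}. Two of them
share at most one point, which is then periodic. Every small Julia set other
than $K_j$ lies in a limb attached to $K_j$ at an angle of $E_j$.

For any $x\in\M^n$, let $\sim_x$ be the equivalence relation on periodic angles
generated by $\lambda_0$ and by the iterates of those pairs of angles in $A_j$
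whose projections land together for $f_{c_j}$. If $P\in\cR$, its periodic
lamination is $\sim_{\chi(P)}$. By (Q1), on any finite set of angles, $\sim_y$ is
contained in $\sim_x$ for $y$ near $x$. The only identifications that can be
missing come from parabolic cycles of the $f_{c_j}$.

\begin{thm}[{\cite[Theorems B and C]{IK}}]\label{IK}
For any postcritically finite hyperbolic polynomial, the straightening map,
defined with external markings, is injective, and its image contains all
hyperbolic maps. In particular $\chi$ is injective, and $\chi(\cR)$ contains
every tuple of hyperbolic parameters.
\end{thm}

\subsection{Tools}
{\bf Parabolic implosion, box mappings}

The first tool is a consequence of the existence and continuity of perturbed
Fatou coordinates; see \cite{Do}, \cite[\S7]{Sh} and \cite{Ou}.

\begin{thm}\label{implosion}
Let $z$ belong to a parabolic cycle $O$ of $P$ with $\nu(O)=1$ and ray period
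$r$. Let $P_k\to P$, and let $\phi_k$ be the local inverse of $P_k^r$ near $z$.
Suppose a cycle of period $r$ colliding at $O$ has multiplier $\rho_k$, with
$2\pi\ii/\log\rho_k-k$ bounded. Let $X$ be a compact subset of a small repelling
petal at $z$. Then there is $C$ such that, for large $k$, the sets
$\phi_k^s(X)$ are defined for $s\le k-C$, and $\phi_k^{k-C}(X)$ stays in a compact
subset of an attracting petal.
\end{thm}

A \emph{box mapping} is, for us, a holomorphic map $F:\mathcal U\to\mathcal V$
with finitely many critical points, of the following form. The range is a
finite union of Jordan discs with disjoint closures. The domain is a union of
Jordan discs with disjoint closures, each compactly contained in $\mathcal V$
and mapped properly onto a component of $\mathcal V$. Such a map is
\emph{dynamically natural} in the sense of \cite{CDKS} when two conditions hold:
the components of $\mathcal U$ are surrounded in $\mathcal V$ by annuli with
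moduli bounded below, and almost every non-escaping point accumulates on a
critical fiber.

\begin{thm}[\cite{KS}, {\cite[Theorem 6.1]{CDKS}}]\label{box}
Let $F,F'$ be non-renormalizable dynamically natural box mappings induced by
polynomials. Then $F$ has no invariant line field on its non-escaping set.
Suppose $\Psi:\mathcal V\to\mathcal V'$ is quasiconformal, maps $\mathcal U$ onto
$\mathcal U'$, and conjugates the maps on the boundaries of the components of
$\mathcal U$. If $F$ and $F'$ are combinatorially equivalent with respect to
$\Psi$, they have a quasiconformal conjugacy equal to $\Psi$ on
$\mathcal V\setminus\mathcal U$.
\end{thm}

\section{Outline of the Results}

If $c_j$ is parabolic or Misiurewicz, the critical orbit of $f_{c_j}$ converges
to a cycle in the Julia set. Take the periodic angles of $A_j$ whose projections
land on this cycle, together with their iterates. Let $\Theta_j$ be the union of
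their $\sim_x$-classes. Two such sets are equal or disjoint, and
$\Theta_j=\Theta_l$ says that tuning glues the two cycles together. Put
\begin{align*}
\Sigma_1&=\{x:\ \Theta_j=\Theta_l\text{ for some }j\ne l\text{ with }c_j,c_l
\text{ parabolic}\},\\
\Sigma_2&=\{x:\ \Theta_j=\Theta_l\text{ for some parabolic }c_j
\text{ and Misiurewicz }c_l\},
\end{align*}
and $\Sigma=\Sigma_1\cup\Sigma_2$.

\begin{thm}[Main Theorem]\label{main}
Let $f_0$ be the center of any hyperbolic component of disjoint type in degree
$d\ge3$.
\begin{itemize}
\item[(a)] The map $\chi$ is a homeomorphism from $\cR$ onto
$\prod_{j}(\M\setminus T_j)$.
\item[(b)] Its inverse extends to a homeomorphic embedding
\[
h:\M^{d-1}\setminus\Sigma\longrightarrow\Cd .
\]
The polynomial $h(x)$ is tame, and its periodic lamination is $\sim_x$.
\item[(c)] The inverse of $\chi$ has no limit at any point of $\Sigma$.
\end{itemize}
\end{thm}

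The set $\Sigma$ lies in a countable union of slices obtained by fixing two
coordinates. For cubics it is countable. It is empty when $f_0$ is primitive,
and we recover the embedding of \cite{IK}.

Now let $h_{p/q,m}$ be one of the embeddings of \cite[Theorem 3.1]{EY}. We
identify its factors $\M_{p/q}$ with $\M$ by straightening, and regard its values
as monic centered cubics. The Hubbard tree of the center is a star about the
fixed point where $2q$ rays land. Hence $E_1=E_2=\{0\}$, $T_1=T_2=\{1/4\}$, and
$h_{p/q,m}=\chi^{-1}$. Let $\mathcal B$ be the set of $c\in\M$ for which the
critical orbit lands on the $\beta$-fixed point. Theorem~\ref{main} becomes:

\begin{thm}\label{cubic}
For every $p/q$ and $m$, the map $h_{p/q,m}$ extends to a homeomorphic embedding
of the complement in $\M\times\M$ of
\[
\{(1/4,1/4)\}\ \cup\ (\{1/4\}\times\mathcal B)\ \cup\ (\mathcal B\times\{1/4\}),
\]
with the $2q$ rays still landing together. It has no limit at any of the omitted
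points. In particular it has none at $(1/4,-2)$, and
\cite[Conjecture 3.1]{EY} is false.
\end{thm}

The coordinates of \cite{EY} identify a marked cubic with its conjugate by
$z\mapsto-z$. This creates no new limits, since each omitted point has small
neighborhoods that meet $(\M\setminus\{1/4\})^2$ in a connected set.

We do not describe the set of limits at a point of $\Sigma$, and we say nothing
about components of other types.

The paper is organized as follows. In \S\ref{limits} we study an arbitrary limit
of polynomials in $\cR$. In \S\ref{neutral} we show that the limit is unique when
all coordinates have type N; the argument there is algebraic and topological.
In \S\ref{rigidity} we enclose the non-repelling cycles in polynomial-like maps
which persist under perturbation. This reduces the general case to the previous
one and proves (a) and (b). Part (c) is proved in \S\ref{disc}.

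\section{Limits of renormalizable polynomials}\label{limits}

Let $\cD=(\operatorname{int}\M)^n$, a dense subset of $\M^n$. The
\emph{impression} $I(x)$ of $x\in\M^n$ is the set of limits of sequences
$P_k\in\cR$ such that
\[
x_k=\chi(P_k)=(c_{1,k},\dots,c_{n,k})\in\cD,\qquad x_k\to x .
\]
When $I(x)$ is a single point we call it $h(x)$. The map $h$ is continuous on the
set where it is defined.

In this section we fix $P\in I(x)$ and a sequence $P_k\to P$ as above, and pass
to subsequences freely. We may assume $\omega_j(P_k)\to\omega_j$, and we give
$\omega_j$ the type of $c_j$.

\subsection{A stable puzzle}

For each $l$ of type Y or R, apply Lemma~\ref{quad} to $f_{c_l}$, with $E$ the set
of landing points of the angles in $E_l$. There are infinitely many choices. So
we may assume that the cycle misses $E$ and the critical orbit of $f_{c_l}$, and
that the corresponding angles in $A_l$ are stable for $P$ and land off its
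critical orbits. In type R we take the renormalization period larger than the
period of every unstable periodic ray and non-repelling cycle of $P$.

Let $Z$ be the union of the resulting cycles of $P$. To any given depth, its
puzzle persists for $P_k$. We say that a piece \emph{meets} a small Julia set if
the corresponding piece of $P_k$ does for large $k$. The orbit of $\omega_j$
visits only pieces that meet $K_j$ or one of its images.

\begin{lem}\label{puzzle}
\begin{itemize}
\item[(i)] The combinatorics of the puzzle depends only on $x$ and the chosen
angles.
\item[(ii)] Let $l$ have type Y or R. Deep pieces which contain $\omega_l$, or are
adjacent to a point of $Z$ on $K_l$, meet no small Julia set other than $K_l$.
The nest of $\omega_l$ is not periodic in type Y. In type R it is periodic, with
first return map of degree two.
\item[(iii)] The nest of a critical point of type N is periodic. The fibers in its
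cycle, which we call \emph{clusters}, contain no vertex and no critical point of
type Y or R.
\end{itemize}
\end{lem}

\begin{proof}
For $P_k$, each vertex lies on a preimage of some $K_l$, at a point to which no
limb is attached. The rays landing there are determined by $\lambda_0$ and
$f_{c_l}$, which gives (i). The puzzle traces on $K_l$ the puzzle of $f_{c_l}$,
and it does not touch the small Julia sets of type N.

Suppose a nest meets two small Julia sets $K$ and $K'$ at every depth. It then
contains the point of $K$ where the limb containing $K'$ is attached, and only
one nest does so. The image of the nest under a common period of $K$ and $K'$
has the same property, so the nest is periodic. If $K=K_l$, its trace is
therefore a periodic nest of $f_{c_l}$ around a point of $E$. By
Lemma~\ref{quad} this excludes the nests in (ii), and the rest of (ii) follows
from the same lemma.

Only one nest meets a given small Julia set of type N, so that nest is periodic.
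If a cluster contained a vertex, one of its images would contain a point of
$Z$. This, like the presence of a critical point of type Y or R, contradicts
(ii).
\end{proof}

A critical point which is attached to a cycle, or lies in an immediate parabolic
basin, has a periodic nest. By our choice of periods it has type N. Thus all
non-repelling cycles and their immediate basins lie in clusters, and
\begin{equation}\label{count0}
\#\{\text{attracting or irrationally indifferent cycles}\}+\sum_O\kappa(O)
\le\#\{j:\ c_j\text{ has type N}\}.
\end{equation}
If every coordinate has type N there is no puzzle, and \eqref{count0} follows
directly from Theorem~\ref{sep}.

\subsection{Non-repelling cycles}

Let $c_j$ have type N. After passing to a subsequence, one of two cases occurs.
In each we define a non-repelling cycle $O_j$ of $P$.

\medskip\noindent
{\bf Case A.} \emph{There is a hyperbolic component $H$ with $c_j\in\overline H$
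such that the $c_{j,k}$ lie in $H$, or in limbs of $H$ whose denominators tend to
infinity.}

Let $a_k\in K_j(P_k)$ correspond to a point of the cycle which is attracting on
$H$. No given periodic ray lands on its cycle when $k$ is large. In particular
$a_k$ lies on only one small Julia set, and its period is $p_j$ times that of
$H$. Its multiplier tends to the multiplier $\rho$ of the corresponding cycle of
$f_{c_j}$. This is clear if $c_{j,k}\in H$. Otherwise the rotation numbers at $a_k$
have unbounded denominators and converge to $\arg\rho/2\pi$, and the Yoccoz
inequality \cite{Hu} applies. Let $O_j$ be the limit of the cycle of $a_k$.

\medskip\noindent
{\bf Case B.} \emph{The parameter $c_j$ is the root of a primitive component, and
the $c_{j,k}$ lie outside its wake.}

By (Q1), the characteristic pair of $c_j$ is a limit of periodic pairs, each of
which is present for $c_{j,k}$ when $k$ is large. Their lifts to $A_j$ are pairs of
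$P_k$, and all but finitely many are stable for $P$. Since $\lambda_P$ is closed,
some periodic angles $\theta,\theta'\in A_j$ over the characteristic pair land
together for $P$. For $P_k$ they land on two different cycles. Hence for $P$ they
land on a parabolic cycle, which we call $O_j$.

\medskip
A cycle whose multiplier is not a root of unity is the limit of only one cycle
of bounded period. So the $O_j$ with $c_j$ not parabolic are distinct, and
\eqref{count0} gives
\begin{equation}\label{count}
\sum_O\kappa(O)\le\#\{j:\ c_j\text{ is parabolic}\}.
\end{equation}
If all the $O_j$ are distinct, then $P$ is tame and has no other non-repelling
cycles.

\begin{lem}\label{radial}
Let $x\notin\Sigma_1$. Suppose that each parabolic $c_j$ is approached inside the
component of which it is the root, with real multiplier. Then $P$ is tame.
\end{lem}

\begin{proof}
Let $t<1$ be the multiplier at $a_k$ and $r$ its period. On the immediate basin,
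$P_k^r$ is conformally conjugate to $w\mapsto w(w+t)/(1+tw)$. The invariant radius
$[0,1)$ joins $a_k$ to a point of the root cycle. Its points are moved a
hyperbolic distance $O(1-t)$. The basins are uniformly bounded, so any limit of
these arcs is a continuum of fixed points of $P^r$, hence a point. Thus the root
cycle also converges to $O_j$.

Since $x\notin\Sigma_1$, the root cycles of different indices are different. For
a parabolic cycle $O$ put $J(O)=\{j:O_j=O\}$. Then
$\kappa(O)\ge\nu(O)\ge\max(1,2|J(O)|-1)$. Comparison with \eqref{count} forces
$\kappa(O)=|J(O)|=1$.
\end{proof}

\subsection{Periodic rays}

In general, a ray landing at a parabolic point may pass through a basin after
perturbation and land far away. This does not happen for tame polynomials.

\begin{lem}\label{rays}
Let $Q_k\to Q$ in $\Cd$ with $Q$ tame, and let $\theta$ be periodic. Every
Hausdorff limit $L$ of the closed rays $\overline{R_{Q_k}(\theta)}$ lies in the
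union of $\overline{R_Q(\theta)}$ and the immediate parabolic basins at
$z=z_Q(\theta)$. In particular $L\cap J(Q)=\{z\}$ and $z_{Q_k}(\theta)\to z$.
\end{lem}

\begin{proof}
We may assume $z$ parabolic. Let $r$ be the period of $\theta$ and $G=Q^r$. The
ray segment from $w$ to $Q_k^r(w)$ has hyperbolic length $r\log d$ in
$\C\setminus K(Q_k)$. On bounded sets, its diameter is therefore at most a
constant times its distance to $K(Q_k)$. Every point of $J(Q)$ is a limit of
points of $K(Q_k)$. Hence each point of $L\cap K(Q)$ is fixed by $G$ or lies in a
$G$-invariant Fatou component.

Let $\Omega$ be the union of the immediate basins at $z$. Each is a Jordan domain
\cite{RY} on which $G$ has degree two, so $z$ is the only fixed point on its
boundary. Therefore $\Lambda=\overline{R_Q(\theta)}\cup(L\cap\Omega)$ is closed and
meets $K(Q)\setminus\Omega$ only at $z$.

Suppose $L\ne\Lambda$, and take $\epsilon>0$ small. Follow $R_{Q_k}(\theta)$ from
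infinity to its first point at distance $\epsilon$ from $\Lambda$, and let $w$ be
a limit of these points. Then $w\in K(Q)\setminus\Omega$. By the first paragraph
its $G$-orbit remains in $K(Q)\setminus\Omega$, and by construction it remains
within $\epsilon$ of $\Lambda$. So the orbit stays in a small neighborhood of $z$
without entering a petal. This forces $w=z$, a contradiction.
\end{proof}

\begin{lem}\label{structure}
Let $P\in I(x)$ be tame. Then the $O_j$ are distinct and are all the
non-repelling cycles of $P$. For parabolic $c_j$, the periodic rays landing on
$O_j$ are those of $\Theta_j$. The periodic lamination of $P$ is $\sim_x$. In
particular $x\notin\Sigma_1$.
\end{lem}

\begin{proof}
Exactly two cycles of $P_k$ collide at each parabolic cycle $O$. By
Lemma~\ref{rays}, the rays landing on $O$ land on these two. If $O=O_j$ arises
from Case A, one of the two is the cycle of $a_k$, which carries none of the
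rays. If it arises from Case B, both carry rays, and $K_j$ contains a point of
each near one point of $O$. An equality $O_j=O_l$ with $j\ne l$ would thus give
three colliding cycles, or two small Julia sets with two common points. So the
$O_j$ are distinct, and by \eqref{count0} there are no others.

Next we show that the rays of the parabolic cycle of $f_{c_j}$ lift to rays
landing on $O_j$ with the same identifications. In Case B this holds by
construction. In Case A, let $f_1\in\cR$ have the center of $H$ as $j$th coordinate
and $0$ elsewhere. Let $V$ be its Fatou component corresponding to $a_k$, and $s$
its period. Any given pair of $f_1$ landing on $\partial V$ is a pair of $P_k$ for
large $k$, with $a_k$ on the side of $V$. Indeed, the bifurcations of such a pair
affect only finitely many limbs of $H$.

Let $z=\lim a_k$, and let $\theta$ land at $z$. If $R_{f_1}(\theta)$ does not land on
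$\partial V$, some pair landing on $\partial V$ separates it from $V$. For $P_k$ this
pair separates $a_k$ from a ray whose landing point also tends to $z$. So the
Hausdorff limit of the pair contains $z$. By Lemma~\ref{rays}, its periodic
iterates land on $O_j$. In either case we have a periodic angle $\theta'$ which
lands on $\partial V$ for $f_1$ and on $O_j$ for $P$.

Write $(P^s)'(z)=e^{2\pi\ii p/q}$. The orbit of $\theta'$ under multiplication by
$d^s$ lands at one point of $O_j$ and has rotation number $p/q$. For $f_1$ it
therefore lands on the cycle of $\partial V$ with that rotation number, which is
the root of $V$ when $q=1$. These are the rays of the parabolic cycle of
$f_{c_j}$, as claimed.

By Lemma~\ref{rays}, periodic pairs of $P_k$ are pairs of $P$. With the claim, this
shows that $\sim_x$ is contained in the periodic lamination of $P$. Conversely, a
periodic pair of $P$ at a repelling point is a pair of $P_k$. The rays at a point
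of $O_j$ land, for $P_k$, on the colliding cycles. We have just identified those
cycles, and their rays near one point of $O_j$ are $\sim_x$-equivalent.
\end{proof}

\section{Parameters with non-repelling cycles}\label{neutral}

\subsection{No parabolic coordinate}

\begin{prop}\label{regular}
If no coordinate of $x$ is parabolic, then $I(x)$ is a single point
$h(x)\in\cR$, and $\chi(h(x))=x$.
\end{prop}

\begin{proof}
By \eqref{count}, a polynomial $P\in I(x)$ has no parabolic cycle. All rational
angles are stable, so $P\in\cR$. Continuity gives $\chi(P)=x$, and
Theorem~\ref{IK} gives uniqueness. It remains to see that $I(x)\ne\emptyset$, for
which it suffices that $\cD\subset\chi(\cR)$.

We use induction on the number of queer coordinates of $x\in\cD$, starting from
Theorem~\ref{IK}. Let $c_j$ lie in a queer component $\Delta$. Replace it by a
point of $\partial\Delta$, which is a limit of hyperbolic parameters. By induction
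and the first paragraph, the new tuple is $\chi(P)$ for some $P\in\cR$.

Near $P$ the quadratic-like restrictions form analytic families. Their
straightenings $\chi_l$ are continuous, and holomorphic over the interior of
$\M$ \cite{DH}. So $P$ lies on a nonconstant holomorphic disc on which
$\chi_l=c_l$ for all $l\ne j$. Points of this disc near $P$ with $\chi_j\in\M$ belong
to $\cR$. Indeed, finitely many pairs of $\lambda_0$ separating the critical points
persist. The critical orbits stay in the small Julia sets, so these pairs pull
back as they do for $f_0$, and the rest of $\lambda_0$ follows by closure.

By injectivity, $\chi_j$ is not constant on the disc. It is therefore open at
$P$ \cite[Theorem 4]{DH} and takes a value in $\Delta$. Deforming along the
invariant line field of that $K_j$ yields every value in $\Delta$ and leaves the
other coordinates unchanged.
\end{proof}

\subsection{Crossing one root}

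\begin{prop}\label{line}
If all coordinates of $x$ but one are hyperbolic, then $I(x)$ is a single point.
\end{prop}

\begin{proof}
We may assume that the remaining coordinate $c_j$ is the root of a component
$H$. Let $x_t$ be obtained by moving it to the point of $H$ with multiplier
$t\in(0,1)$. We show that every $P\in I(x)$ equals $\lim_{t\to1}h(x_t)$.

By \eqref{count}, $P$ is tame. Let $r$ be the ray period of its parabolic cycle.
Consider an algebraic curve through $P$ on which the $n-1$ attracting
multipliers are constant. By Lemma~\ref{finite} the parabolic cycle does not
persist on it. So the curve contains a path $P_t\to P$, as $t\to1$, on which a
colliding cycle of period $r$ has multiplier $t$. This path lies in one
hyperbolic component of disjoint type.

Near each point of the parabolic cycle, $P_t^r$ has exactly one repelling fixed
point. By Lemmas~\ref{rays} and~\ref{structure}, the periodic lamination of $P_t$
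is therefore $\sim_x$. By Lemma~\ref{determine}, $P_t$ and $h(x_t)$ lie in the same
component.

The attracting cycles of $P$ avoid the limits of periodic rays. Hence they occupy
the same regions of Theorem~\ref{sep} for $P_k$, for $P$ and for $P_t$, and their
labels agree. Thus $\chi(P_t)=x_t$.
\end{proof}

\subsection{All coordinates of type N}

\begin{prop}\label{pure}
If every coordinate of $x$ has type N and $x\notin\Sigma_1$, then $I(x)$ is a
single tame polynomial.
\end{prop}

\begin{proof}
First, $I(x)$ is connected. Let $V$ be a product of neighborhoods as in (Q3). Any
two hyperbolic tuples in $V$ can be joined by changing one coordinate at a time
within $V$. By Proposition~\ref{line}, $h$ is defined and continuous along these
moves. If a tuple in $\cD\cap V$ has queer coordinates, let them range over the
closures of their components. By Proposition~\ref{regular} this gives a
connected image, which meets the closure of the image of the hyperbolic tuples
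in $V$. Thus $h(\cD\cap V)$ lies in a continuum, and these continua converge to
$I(x)$ as $V$ shrinks.

By Lemma~\ref{radial}, $I(x)$ contains a tame polynomial $P$. It suffices to show
that $P$ is isolated. Let $P'_m\in I(x)$ tend to $P$, with cycles $O'_{j,m}$. We may
assume that for each $j$ the same one of Cases A and B occurs for all $m$.

For parabolic $c_j$, the cycles $O'_{j,m}$ converge to the landing cycle of
$\Theta_j$ for $P$. In Case A this follows from Lemma~\ref{structure}, applied to a
diagonal sequence of approximants. In Case B it follows from Lemma~\ref{rays}.
So for large $m$ the $n$ cycles $O'_{j,m}$ are distinct. Their periods and
multipliers range over a finite set, and Lemma~\ref{finite} gives $P'_m=P$.
\end{proof}

\section{Rigidity}\label{rigidity}

We now assume that some coordinate of $x$ has type Y or R, so that there is a
puzzle.

Let $P$ and $P'$ have corresponding puzzles, and let $B$ be the conformal
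conjugacy between their basins of infinity which preserves external angles. For
each $m$ there is a quasiconformal homeomorphism $\varphi$ of $\C$ which equals $B$
on $\Gamma_m$ and outside its equipotential. Near the repelling vertices one
constructs it equivariantly, using the quotient tori.

Consider a periodic nest, with first return map $F:Y^1\to Y^0$ between two deep
pieces. After thickening, $F$ is polynomial-like or univalent, and the rays
landing on the fiber give it an external marking. We call the nest
\emph{matched} if $F$ is univalent, or hybrid equivalent to $F'$ respecting the
markings.

In that case the usual pullback argument extends $\varphi|_{Y^0\setminus Y^1}$ to a
hybrid conjugacy $\psi$ on $Y^0$, without increasing the dilatation; here $m$ is
the depth of $Y^1$. See \cite[Proposition 6]{DH} and \cite[\S5]{EY}. The map
$\psi$ equals $B$ on the boundaries of the pieces of the nest, and on the rays
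landing on its fiber.

\subsection{Periodic nests}

\begin{lem}\label{typeR}
Let $P\in I(x)$ and let $c_l$ have type R. The first return map $F$ of the nest of
$\omega_l$ is hybrid equivalent to the corresponding renormalization $f$ of
$f_{c_l}$.
\end{lem}

\begin{proof}
Both quadratic-like maps persist, giving $F_k\to F$ and $f_k\to f$. The hybrid
equivalence on $K_l(P_k)$ conjugates $F_k$ to $f_k$ along their critical orbits and
respects rays. If the Julia sets are connected for infinitely many $k$, continuity
of straightening gives the result.

Otherwise $c_{l,k}$ lies in a decoration of the small copy of $\M$; compare the
carrots of \cite{DH,PR1}. Consider the pair landing at the $\beta$-fixed point of
the renormalization. Both critical values lie behind a preimage of this pair,
with one and the same dyadic address $\vartheta_k$.

Straighten $F_k$ and $f_k$ continuously in $k$. The pair is invariant and moves
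continuously. So in the B\"ottcher coordinate of either straightened map, the
region behind it lies in a fixed Stolz angle at $1$. Both critical values
therefore lie in a Stolz angle of fixed aperture at $e^{2\pi\ii\vartheta_k}$.

Their potentials are comparable. To see this, refine the puzzle by a cycle from
a deeper renormalization. The closed pieces touching the small Julia set then
form a basis of its neighborhoods in the filled Julia set. The conjugacy
respects pieces, so the two critical orbits leave the domains of $F_k$ and $f_k$
at times differing by a bounded amount.

Hence the two straightenings are a bounded hyperbolic distance apart in
$\C\setminus\M$. They converge to points of $\M$, and these points must coincide.
\end{proof}

\begin{lem}\label{clusters}
Let $x\notin\Sigma_1$ and $P,P'\in I(x)$, with a puzzle chosen for both. Then $P$
and $P'$ are tame, and all periodic nests are matched.
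\end{lem}

\begin{proof}
By Lemma~\ref{typeR}, only clusters need attention. Choose $m$ exceeding the depths
of the pieces $Y^1$ of their first return maps. Replace each coordinate $c_l$ of
type Y or R by a hyperbolic parameter $c_l^\sharp$ with the same puzzle to depth
$m$ and the same landing pattern of contact angles. This turns $x$ and $x_k$ into
tuples $x^\sharp\notin\Sigma_1$ and $x_k^\sharp\in\cD$.

By Proposition~\ref{pure}, $P_k^\sharp=h(x_k^\sharp)$ converges to the tame
polynomial $P^\sharp=h(x^\sharp)$. By Lemma~\ref{structure} the angles of the puzzle
are stable for $P^\sharp$, which thus has the same puzzle to depth $m$. We will
match each cluster of $P$ with that of $P^\sharp$. Since $P^\sharp$ does not depend
on $P$, this proves the lemma.

Let $F_k$ and $F_k^\sharp$ be the first return maps of the cluster for $P_k$ and
$P_k^\sharp$. All their critical points come from coordinates of type N, so their
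Julia sets are connected. Straighten them with their markings. Both results are
renormalizable with respect to one postcritically finite hyperbolic polynomial,
namely the straightened cluster obtained by setting the coordinates of type N in
$x^\sharp$ equal to $0$. Their renormalizations are built from the same quadratic
maps $f_{c_{j,k}}$, with the same markings. By Theorem~\ref{IK} the two
straightenings coincide.

Thus $F_k$ and $F_k^\sharp$ are matched. The graphs $\Gamma_m$ move holomorphically
near $P$ and $P^\sharp$, so the conjugacies may be taken uniformly quasiconformal.
In the limit we obtain a quasiconformal conjugacy $\psi$ from $F^\sharp$ to $F$. It
respects the markings and is conformal on attracting basins. In particular $P$ is
tame.

Restrict the Beltrami coefficient of $\psi$ to the cluster, spread it by
$P^\sharp$, and extend it by zero. The resulting deformation of $P^\sharp$
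preserves the multipliers of its $d-1$ non-repelling cycles. It is therefore
trivial, by Lemma~\ref{finite}. So the normalized solution $\xi$ of this Beltrami
equation commutes with $P^\sharp$ and is the identity on the basin of infinity.
Then $\psi\circ\xi^{-1}$ is the required hybrid equivalence.
\end{proof}

The next lemma is the only place where $\Sigma_2$ enters the proof of
continuity.

\begin{lem}\label{pin}
Let $x\notin\Sigma$, $P\in I(x)$, and let $c_l$ be a Misiurewicz parameter. For
polynomials in $\cR$ with $l$th coordinate $c_l$, the orbit of $\omega_l$ first
becomes periodic at some time $m$, at the landing point of some
$\theta\in\Theta_l$. Then $P^m(\omega_l)=z_P(\theta)$, and this point is repelling.
\end{lem}

\begin{proof}
By Lemmas~\ref{clusters} and~\ref{structure}, the rays of $\Theta_l$ land on a
repelling cycle. Let $\zeta=z_P(\theta)$. Cut the deep pieces of its nest along the
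rays landing at $\zeta$, and keep the sectors that meet $P_k^m(K_l)$. In the
puzzle of $f_{c_l}$, deep pieces around this cycle contain neither $0$ nor other
points of $E$. So these sectors and their images meet no small Julia set except
the corresponding image of $K_l$, and contain no critical point.

The first return map on each sector is therefore univalent. By the Schwarz
lemma, applied after thickening at $\zeta$, the sectors shrink to $\zeta$. At any
given depth their rays are stable, and their closures contain
$P_k^m(\omega_l)$ for large $k$. The lemma follows.
\end{proof}

\subsection{The pullback argument}

From here on $x\notin\Sigma$. All pieces around critical points are taken deep
enough for Lemma~\ref{puzzle}(ii). Thus the piece around a critical point of
type Y is never visited by another critical orbit. Such a critical point is
\emph{recurrent} if it returns to every piece of its nest.

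\begin{lem}\label{measure}
Let $P\in I(x)$, and let $W$ be a union of pieces, one around each recurrent
critical point of type Y. Almost every point of $J(P)$ enters $W$ or lands in a
periodic critical fiber.
\end{lem}

\begin{proof}
Let $m$ exceed the depths of the pieces of $W$, and be so large that no other
critical point of type Y returns to its piece of depth $m$. Let $X$ consist of the
vertices of $\Gamma_m$ and the closures of the critical orbits of types N and R.
These closures lie in periodic fibers and miss the vertices, by
Lemmas~\ref{quad}, \ref{puzzle} and~\ref{typeR}. So an orbit converging to $X$
lands on a vertex or in a periodic critical fiber.

Let $w\in J(P)$ never enter $W$ and not converge to $X$. Infinitely many of its
iterates are centers of discs of a fixed radius, disjoint from $X$ and contained
in pieces of depth $m$. The pullbacks of these discs to $w$ can meet only
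non-recurrent critical points of type Y, each at most once. They therefore have
bounded degree and shrink to $w$. Since $J(P)$ is nowhere dense, the Koebe theorem
shows that $w$ is not a density point.
\end{proof}

\begin{prop}\label{unique}
If $x\notin\Sigma$, then $I(x)$ is a single point.
\end{prop}

\begin{proof}
Let $P,P'\in I(x)$. For a piece $Y$, let $\dil(Y)$ be the least dilatation of a
quasiconformal map $Y\to Y'$ with boundary values $B$. It is finite, and is
unchanged by univalent pullback. We will bound it on all critical nests, using
the following principle.

\begin{quote}
Let $\mathcal F$ be a family of disjoint pieces. Suppose $\dil$ is bounded on
$\mathcal F$ and on the pieces contained in no member of $\mathcal F$. Then there
is a quasiconformal homeomorphism of $\C$ which equals $B$ on the boundaries of
all these pieces, and on the basin of infinity outside $\bigcup\mathcal F$.
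\end{quote}

To prove it, glue extremal maps on the members of $\mathcal F$ of depth at most
$m$ and on the remaining pieces of depth $m$. Use $B$ elsewhere, and let
$m\to\infty$.

\medskip\noindent
\emph{Step 1: types N and R, and Misiurewicz points.}
On periodic nests $\dil$ is bounded, by Lemma~\ref{clusters}. In the situation of
Lemma~\ref{pin}, the conjugacy $\psi$ of the nest of $z_P(\theta)$ equals $B$ on the
ray $\theta$. It therefore sends $P^m(\omega_l)$ to $(P')^m(\omega'_l)$. Lifting it
along the critical orbit bounds $\dil$ on the nest of $\omega_l$.

\medskip
Now let $\omega_l$ have type Y and infinite orbit. There are two possibilities.
\begin{itemize}
\item[(1)] The orbit avoids the pieces of some depth $s$ adjacent to $Z$. Then,
along the orbit, each piece of depth $m+s$ is compactly contained in the piece of
depth $m$.
\item[(2)] The orbit follows a cycle of $Z$ for arbitrarily long times. On leaving,
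it passes through one of finitely many pieces compactly contained in a fixed deep
piece adjacent to $Z$.
\end{itemize}

\medskip\noindent
\emph{Step 2: non-recurrent points.}
Let $\omega_l$ be non-recurrent and $v=P(\omega_l)$. Its orbit does not land in a
cluster, since the critical orbit of $f_{c_l}$ is infinite. So in both (1) and (2)
it visits infinitely often a piece compactly contained in a deep piece that
contains no cluster. By Lemma~\ref{puzzle}(ii) and non-recurrence, the annulus
between them pulls back univalently to surround $v$. Hence the fiber of $v$ is a
point, and the same holds for $v'$.

Let $W$ be a union of deep pieces around all the critical points not covered by
Step 1. Let $\mathcal F$ consist of the components of the set of points whose
orbits meet $W$. Each member maps univalently onto a component of $W$. A piece
contained in no member maps univalently onto a piece of depth $0$, a piece of a
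nest from Step 1, or one of the finitely many pieces containing a component of
$W$. So the principle applies.

The orbit of $v$ misses $W$, so the resulting map equals $B$ on the boundaries of
the nest of $v$. It therefore sends $v$ to $v'$, and its lift bounds $\dil$ on the
nest of $\omega_l$.

\medskip\noindent
\emph{Step 3: recurrent points.}
For each recurrent $\omega_l$ we find pieces $W_l\Subset W_l^+$ around it, with
$W_l$ a first return domain of $W_l^+$. In case (1) any deep $W_l^+$ will do: the
nest is not periodic, so the return time exceeds $s$.

In case (2), take a critical piece $Y$ of large depth $m$, compactly contained in
the critical piece of depth $0$. The orbit visits a first return domain $V$ of $Y$
with return time at least $m$. Then $V\Subset Y$, and $\partial V$ never comes back
to $Y$. Let $W_l^+$ be the first entry domain of $V$ containing $\omega_l$, and $W_l$
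its first return domain containing $\omega_l$. A common boundary point of $W_l$ and
$W_l^+$ would visit $\partial V$ twice, so $W_l\Subset W_l^+$.

Put $W=\bigcup W_l$. The forward images of $\partial W$ never enter
$\bigcup W_l^+$. It follows that the first return domains of $W$ have disjoint
closures. It also follows that, for each return domain inside $W$, the
corresponding pullback of $W_l^+$ lies in $W$ and has degree at most two. So the
first return map $F$ to $W$ is a box mapping with moduli bounded below. It is
dynamically natural by Lemma~\ref{measure}, and non-renormalizable by
Lemma~\ref{puzzle}(ii). The same holds for $F'$.

Apply the principle to the components of the set of points having a positive
iterate in $W$. This is allowed by Steps 1 and 2. It gives a map $\Psi$ as in
Theorem~\ref{box}. The box mappings are combinatorially equivalent with respect
to $\Psi$, because $B$ matches the puzzles at every depth and $\Psi=B$ on the rays
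outside the return domains. The theorem provides a quasiconformal conjugacy. It
equals $B$ on the basin of infinity outside the return domains, hence on the whole
basin in $W$, by continuation along rays. So $\dil$ is bounded on the remaining
critical nests.

\medskip\noindent
\emph{Step 4: the conjugacy is conformal.}
Now $\dil$ is bounded on all pieces. The principle, with $\mathcal F$ empty,
extends $B$ to a quasiconformal homeomorphism $\Phi$ of $\C$. On the boundary of a
periodic critical fiber, $\Phi$ agrees with the hybrid conjugacy $\psi$, since they
agree at the landing points of rational rays.

Every bounded Fatou component lands in a cluster. Replace $\Phi$ on these
components by the conformal pullbacks of $\psi$. By Bers' lemma (see
\cite[\S2.2]{EY}) the result is a quasiconformal conjugacy, and its Beltrami
coefficient vanishes on all preimages of periodic critical fibers.

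By Lemma~\ref{measure}, almost every other point of $J(P)$ lands in the
non-escaping set of $F$, which carries no invariant line field. So the conjugacy
is conformal. It is tangent to the identity at infinity, and $P=P'$.
\end{proof}

\subsection{Conclusions}

By Propositions~\ref{pure} and~\ref{unique}, $h$ is defined and continuous on
$\M^n\setminus\Sigma$. Its values are tame and have the stated laminations, by
Lemmas~\ref{clusters} and~\ref{structure}.

Let $x\in\prod(\M\setminus T_j)$. For parabolic $c_j$, the set $\Theta_j$ then
contains no angle of a nontrivial class of $\lambda_0$. Hence $x\notin\Sigma$, and
all nontrivial classes of $\lambda_0$ are stable for $h(x)$. So $h(x)\in\cR$ and
$\chi(h(x))=x$. Conversely, $\chi(\cR)\subset\prod(\M\setminus T_j)$, because hybrid
equivalences send repelling cycles to repelling cycles. With Theorem~\ref{IK},
this proves part (a) of Theorem~\ref{main}.

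To see that $h$ is an embedding, it suffices by compactness of $\M^n$ to prove the
following: if $x\notin\Sigma$ and $P=h(x)\in I(x')$, then $x'=x$. Since $P$ is tame,
Lemma~\ref{structure} applies to both tuples, and $\sim_x$ equals $\sim_{x'}$.
Restricting to $A_j$ shows that $c_j$ and $c'_j$ lie in the same wakes.

We now use (Q2). In type Y the two parameters are equal. In type R they are equal
by Lemma~\ref{typeR}. In type N they lie in the closure of one component $H$. By
Lemma~\ref{rays}, an attracting or irrationally indifferent cycle of $P$ lies on
the same side of each periodic pair as its continuations do. Periodic pairs of
$\lambda_0$ separate the small Julia sets, so the cycle has the same label $j$ for
$x$ and for $x'$. Therefore $c_j$ and $c'_j$ have the same multiplier, or both are
the root of $H$. This proves part (b).

\section{Discontinuity on the singular set}\label{disc}

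We prove part (c). Suppose that $h=\chi^{-1}$ has a limit $P$ at $x\in\Sigma$, so
that $I(x)=\{P\}$. For each parabolic $c_j$, let $H_j$ be the component of which it
is the root.

\subsection{Two parabolic cycles}\label{corner}

Let $x\in\Sigma_1$. Keep the non-parabolic coordinates fixed, and move each
parabolic one into $H_j$, with multiplier $\rho_j$ near $1$. The set of such
multipliers is connected. So as all $\rho_j\to1$, the $j$th attracting cycle tends
to a parabolic cycle $O_j$ of $P$, independently of the manner of approach. Put
$J(O)=\{j:O_j=O\}$.

By Lemma~\ref{structure}, $P$ is not tame. By \eqref{count}, the $O_j$ are therefore
not all distinct. Cycles with $|J(O)|\le1$ satisfy $\kappa(O)\ge|J(O)|$, so
\eqref{count} also gives a cycle $O$ with
\[
|J(O)|\ge2,\qquad \nu(O)\le\kappa(O)\le|J(O)| .
\]
Besides the attracting cycles, at most one cycle collides at $O$.

Let $r$ be the ray period of $O$ and $z\in O$. The sum of the holomorphic indices
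$1/(1-\mu)$ of the $r$th iterate, over its fixed points near $z$ with multipliers
$\mu$, is a contour integral. It is therefore bounded. The attracting cycles
contribute
\[
\sum_{j\in J(O)}\frac{w_j}{1-\rho_j}+O(1),
\]
where the $w_j$ are positive constants.

If no other cycle collides, real $\rho_j$ make this sum unbounded, a contradiction.
If one other cycle collides, its multiplier tends to $1$, so its contribution is
unbounded. Choose nonzero real $b_j$ with $\sum w_jb_j=0$, and put
$1/(1-\rho_j)=1+\ii b_jt$ with $t\to\infty$. Then $|\rho_j|<1$ and $\rho_j\to1$, while the
attracting contribution is bounded. This is again a contradiction.

\subsection{A critical orbit landing on a parabolic cycle}

Let $x\in\Sigma_2\setminus\Sigma_1$, with $c_j$ parabolic, $c_l$ Misiurewicz and
$\Theta_j=\Theta_l$. The idea is that, when $c_j$ is approached tangentially, $K_l$
spirals into the shared point along loops of definite size. We move $c_l$ so as
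to put the critical orbit on the first loop.

By Lemma~\ref{radial}, $P$ is tame. Choose $m$ such that $f_{c_l}^m(0)$ is periodic,
and let $t$ be the angle of a ray landing there. Let $\theta\in A_l$ lie over $t$,
with period $r$. By Lemma~\ref{structure}, $z=z_P(\theta)$ lies on the parabolic
cycle $O_j$. For $y\in\chi(\cR)$ put
\[
u(y)=h(y)^{mp_l}(\omega_l).
\]
If the $l$th coordinate of $y$ is $c_l$, then $u(y)=z_{h(y)}(\theta)$, which tends to
$z$ by Lemma~\ref{rays}. The limits of $h(y)$ and of $\omega_l$ do not depend on the
manner of approach. Hence
\begin{equation}\label{u}
u(y)\to z\quad\text{as }y\to x .
\end{equation}
In particular the orbit of $\omega_l$ under $P$ is finite.

Let $t_0$ be close to $t$ and land at a vertex of the puzzle of $f_{c_l}$. Put
$t_s=t+2^{-sr/p_l}(t_0-t)$, and let $\theta_s\in A_l$ lie over $t_s$. We may take
$\theta=\lim\theta_s$. For $Q\in\Cd$, let $\gamma_s$ be the arc which starts at
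$w_s=z_Q(\theta_s)$, climbs this ray to potential $d^{-rs}$, and follows the
equipotential to $R_Q(\theta)$. Then $Q^r(\gamma_{s+1})=\gamma_s$.

For $Q=P$, the arc $\gamma_0$ misses the closure of the postcritical set, by
Lemma~\ref{puzzle}(ii). So the diameters of its pullbacks $\gamma_s$ tend to zero.
Their endpoints on $R_P(\theta)$ tend to $z$, hence so do the arcs.

Shift the index $s$. We may then assume that the continuum $X$ formed by
$\gamma_0$, $\gamma_1$ and the segment of $R_P(\theta)$ between them lies in a small
repelling petal. We may also assume that the local inverse $\phi$ of $P^r$ sends
$\gamma_0$ to $\gamma_1$. The $\theta_s$ are stable, so the same holds for $Q$ near
$P$. By uniqueness of lifts,
\begin{equation}\label{w}
\phi_Q^s(w_0)=w_s\quad\text{as long as }\phi_Q^s(X)\text{ is defined.}
\end{equation}

The same reasoning applies to $f_c$ for $c$ near $c_l$, where the periodic point is
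repelling. There the landing point of $t_k$ extends to a holomorphic function of
$c$, which converges uniformly to the periodic point as $k\to\infty$. By Hurwitz's
theorem there are Misiurewicz parameters $c^{(k)}\to c_l$ for which the ray $t_k$
lands at $f_{c^{(k)}}^m(0)$.

Define $y_k\to x$ as follows. The $l$th coordinate is $c^{(k)}$. The $j$th is the
point of $H_j$ with multiplier
\[
\rho_k=\exp\frac{2\pi\ii}{k-\ii},\qquad |\rho_k|<1 .
\]
Any other parabolic coordinate is approached inside its component, and the rest
are fixed. Then $y_k\in\chi(\cR)$ by part (a), and $Q_k=h(y_k)\to P$.

By construction $u(y_k)=w_k$. The attracting cycle with multiplier $\rho_k$ has
period $r$ and collides at $O_j$. By Theorem~\ref{implosion} and \eqref{w}, there is
$C$ such that
\[
Q_k^{rC}(u(y_k))=w_{k-C}=\phi_{Q_k}^{k-C}(w_0)
\]
stays in a compact subset of an attracting petal, away from $z$. By \eqref{u}, the
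left side tends to $z$. This contradiction completes the proof of
Theorem~\ref{main}, and with it that of Theorem~\ref{cubic}. \qed

\end{document}
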